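# A Baker-type decomposition and a PTAS for graphs excluding a biclique as an induced minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time approximation scheme (PTAS) for Maximum Weight Independent Set (MWIS) in graphs with no $K_{s,s}$ induced minor, for every fixed $s$. The scheme applies in particular to even-hole-free graphs. The best previous schemes ran in quasi-polynomial time. It follows from a structure theorem: deleting an $\varepsilon$-fraction of any vertex weighting leaves a graph of bounded tree-independence number. Excluding a biclique is also necessary for this, so we determine exactly which induced-minor-closed classes have such decompositions.

## 1. Introduction

An *induced minor* is obtained by deleting vertices and contracting edges. The *independence number* of a tree decomposition is the largest size of an independent set inside one bag. Its minimum over all tree decompositions of $G$ is denoted tree-$\alpha(G)$.

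A class is *fractionally tree-$\alpha$-fragile* if for every $\varepsilon>0$ there is an $h$ with the following property. Every graph $G$ in the class has a random vertex set $X$ that contains each vertex with probability at most $\varepsilon$ and always satisfies tree-$\alpha(G-X)\le h$. Galby, Munaro and Yang [14] introduced this notion, following Dvořák [12], to extend Baker's technique [2] to dense graphs.

### Previous results

- Baker's technique applies to all proper minor-closed classes [10, 11], to intersection graphs of fat objects [14], and to *bounded-degree* graphs excluding an induced minor [15].
- For even-hole-free graphs, Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl gave a quasi-polynomial-time approximation scheme (QPTAS) for independent set [7], and then an exact quasi-polynomial algorithm for MWIS [8]. These graphs have unbounded tree-$\alpha$ [22].
- Graphs with no $K_{s,s}$ induced minor have tree-$\alpha$ at most $\tilde O(\sqrt n)$, as shown by Chudnovsky, Codsi, E S and Lokshtanov [5].
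- Bonnet and Chang [3] gave a QPTAS for MWIS in every class excluding an induced minor.

With unit weights, local search in the style of [4] applies to the classes considered here. With general weights, to my knowledge, no PTAS was known even for even-hole-free graphs.

### New results

Two vertex sets are *anticomplete* if they are disjoint and no edge joins them. Otherwise they *touch*. A *packing* is a family of pairwise anticomplete connected sets.

A *$t$-constellation* consists of an independent set of $t$ vertices and a packing of $t$ sets avoiding them, such that each of the vertices has a neighbour in each of the sets. An induced $K_{t,t}$ is an example.

Let $K_t^{(1)}$ be $K_t$ with every edge subdivided once. Let $\mathcal G_t$ be the hereditary class of graphs with no $t$-constellation and no $K_t^{(1)}$ induced minor.

- Every graph with no $K_{s,s}$ induced minor lies in $\mathcal G_{2s}$, since both excluded structures contain $K_{s,s}$ as an induced minor.
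- Even-hole-free graphs lie in some $\mathcal G_t$. A 3-constellation gives three induced paths with common nonadjacent ends and anticomplete interiors, and two of these form an even hole. A large $K_t^{(1)}$ induced minor forces an induced subdivided wall or the line graph of one [1], and both contain even holes.

**Theorem A.** Fix $t$ and $\varepsilon\in(0,1)$. Given $G\in\mathcal G_t$ and $w:V(G)\to\mathbb Q_{\ge0}$, one can compute in deterministic polynomial time

- a set $X$ with $w(X)\le\varepsilon\,w(V(G))$, and
- a tree decomposition of $G-X$ with independence number at most $(2/\varepsilon)^{O_t(1/\varepsilon)}$.

**Theorem B.** MWIS has a deterministic PTAS on $\mathcal G_t$. More generally, so does the problem of finding a maximum-weight induced subgraph in $\Pi$, for any fixed hereditary $\mathrm{CMSO}_2$-definable class $\Pi$ of bounded clique number. Examples are forests, planar graphs and $c$-colourable graphs.

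**Theorem C.** An induced-minor-closed class is fractionally tree-$\alpha$-fragile if and only if it omits some $K_{s,s}$.

Planar graphs have no $K_{3,3}$ induced minor, so Theorem B cannot be improved to an exact polynomial algorithm unless P = NP.

### The idea

Husić, Thomassé and Trotignon [16] base their FPT algorithm for even-hole-free graphs on the observation that *the union of two independent sets induces a forest*. A dense graph can thus be controlled through the sparse graphs spanned by pairs of its independent sets.

We keep only the consequence that two independent sets span linearly many edges. This statement is bilinear, so it extends to the stable set polytope. There it yields separators of small independence number. As in [16], we use the observation twice:

1. to count connected sets with many independent neighbours (Section 4);
2. to cut the graph into pieces, one weight scale at a time (Section 5).

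Other borrowed ideas are shifting over scales [13], region growing [19], and rounding fractional separators with respect to independence number [6].

### Tools and notation

We use three published results.

- **Kühn–Osthus [18].** For every $H$ and $t$, graphs with no $K_{t,t}$ subgraph and no induced subdivision of $H$ have bounded average degree.
- **Mader [21].** Graphs with no $K_t$ minor have average degree bounded in terms of $t$.
- **Korhonen–Lokshtanov [17].** A graph with $n$ vertices, $m$ edges and no $H$ induced minor has a set of $O_H(\sqrt m)$ vertices whose deletion leaves components of at most $2n/3$ vertices.

Throughout, $G\in\mathcal G_t$ and $\alpha(X)=\alpha(G[X])$. We write $\mathrm{STAB}(U)$ for the convex hull of the indicator vectors of independent sets of $G[U]$. It is closed under decreasing coordinates while keeping them nonnegative. For a graph $T$ with vertex weights $p$, put

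$$Q_T(p)=\sum_{(u,v):\ u=v\text{ or }uv\in E(T)}p(u)p(v).$$

## 2. Two independent sets

Let $\mathcal C$ be a packing whose members avoid $U\subseteq V(G)$. The *torso* of $(U,\mathcal C)$ is obtained from $G[U]$ by making $N(C)\cap U$ a clique for each $C\in\mathcal C$.

**Lemma 1.** There are constants $D=D(t)$ and $D'=D'(t,k)$ such that the following hold for all $I,J\subseteq U$ that are independent in $G$.

(a) At most $D(|I|+|\mathcal C|)$ pairs $(u,C)\in I\times\mathcal C$ satisfy $u\in N(C)$. Also, $G[I\cup J]$ is $D$-degenerate.

(b) If $\alpha(N(C)\cap U)\le k$ for all $C\in\mathcal C$, then the torso has at most $D'|I\cup J|$ edges inside $I\cup J$.

*Proof.* (a) These pairs are the edges of a bipartite induced minor of $G$. A $K_{t,t}$ subgraph in it would give a $t$-constellation, and it has no induced subdivision of $K_t^{(1)}$. By Kühn–Osthus, applied to its induced subgraphs, it is $D$-degenerate. For the second claim, use the packing formed by the singletons of $J\setminus I$.

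(b) Let $W=I\cup J$, and orient $G[W]$ with out-degrees at most $D$. Select each vertex of $W$ independently with probability $1/2$. Let $W'$ consist of the selected vertices with no selected out-neighbour. Then $W'$ is independent in $G$.

Define a graph $F$ on $W'$ by joining $u,v$ when $N(C)\cap W'=\{u,v\}$ for some $C\in\mathcal C$. The 1-subdivision of every subgraph of $F$ is an induced minor of $G$. Hence $F$ has no $K_t$ minor, and $|E(F)|=O_t(|W|)$.

Now let $uv$ be a torso edge inside $W$ that is not an edge of $G$, say with $u,v\in N(C)$. We have $|N(C)\cap W|\le2k$. With probability at least $2^{-2k-2D}$, both $u$ and $v$ are selected, while their out-neighbours and all other vertices of $N(C)\cap W$ are not. In that event $uv\in E(F)$. Taking expectations shows that there are $O_{t,k}(|W|)$ such edges. There are at most $D|W|$ other torso edges inside $W$. ∎

## 3. Separators

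The *touching graph* of an indexed family of connected sets of $G$ has one vertex per index. Two vertices are adjacent when their sets touch. Sets may be repeated.

A torso is a touching graph: represent $u$ by the union of $\{u\}$ and all $C\in\mathcal C$ with $u\in N(C)$.

**Lemma 2.** There is $\kappa=\kappa(t)$ such that every touching graph $T$ with vertex weights $c\ge0$ has a set $S$ with $c(S)\le\kappa\sqrt{Q_T(c)}$ for which each component of $T-S$ has weight at most $\frac23c(V(T))+\kappa\sqrt{Q_T(c)}$.

*Proof.* We first show that a touching graph has no $K_t^{(1)}$ induced minor. A model would give connected sets $B_x\subseteq V(G)$, for $x\in V(K_t^{(1)})$, such that for $x\neq y$ the sets $B_x,B_y$ touch exactly when $xy$ is an edge.

For each subdivision vertex $x$, with neighbours $a,b$, replace $B_x$ by a shortest path in $G[B_x]$ from $N[B_a]$ to $N[B_b]$. This path avoids $B_a$: a vertex of $B_a$ could not be its last vertex, and the next vertex would start a shorter path. Likewise it avoids $B_b$. The resulting sets form a $K_t^{(1)}$ induced minor of $G$, a contradiction.

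We may assume $c\ne0$. Repeat the set representing $v$ exactly $\lfloor Mc(v)\rfloor+1$ times. The resulting touching graph has at most $M^2Q_T(c)$ edges when $M$ is large. By Korhonen–Lokshtanov, it has a balanced separator $\hat S$ of size at most $\kappa M\sqrt{Q_T(c)}$.

Let $S$ consist of the vertices all of whose copies lie in $\hat S$. Then $Mc(S)\le|\hat S|$. The surviving copies of a component $K$ of $T-S$ are connected, so

$$Mc(K)\le\tfrac23\bigl(Mc(V(T))+|V(T)|\bigr)+|\hat S|.$$

Divide by $M$ and let $M\to\infty$ along a subsequence on which $S$ is constant. ∎

Let $T$ be a touching graph, and let $\mathcal P$ be a nonempty polytope of nonnegative vectors on $V(T)$. Put

$$\mu(X)=\max_{p\in\mathcal P}p(X).$$

This function is monotone and subadditive. Call $(T,\mathcal P)$ *$a$-sparse* if

- **(S1)** $Q_T(p\mathbf 1_X)\le a\,p(X)$ for all $p\in\mathcal P$ and $X\subseteq V(T)$;
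- **(S2)** $\mu(X\cup Y)=\mu(X)+\mu(Y)$ whenever $X,Y$ are anticomplete in $T$.

Let $\nu(X)$ be the maximum size of an induced matching of $T[X]$.

**Lemma 3.** There is $m_0=m_0(t,a)$ with the following property. Let $(T,\mathcal P)$ be $a$-sparse, and let $X$ satisfy $m:=\mu(X)\ge m_0$ and $\nu(X)\le2^{m^{1/30}}$. Then $X$ has a partition $X_1,S,X_2$, with $X_1,X_2$ anticomplete in $T$, such that

$$\mu(S)\le m^{0.9},\qquad 0.05m\le\mu(X_i)\le0.95m\quad(i=1,2).$$

If $\mathcal P$ is a single rational vector, the partition can be found in polynomial time.

*Proof.* We work in $T[X]$ and take $m_0$ large enough for the estimates below. Choose $p_0\in\mathcal P$ with $p_0(X)=m$.

*Step 1: a fractional separator.* For $\ell\in[0,1]^X$, let $\operatorname{dist}_\ell(u,v)$ be the minimum of 1 and the $\ell$-weights of all $u$–$v$ paths, ends included. Let $\mathcal L$ be the set of those $\ell$ for which

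$$\mathbb E\operatorname{dist}_\ell(u,v)\ge0.2,$$

where $u,v$ are drawn independently from the distribution $p_0/m$ on $X$. Distances are concave in $\ell$, so $\mathcal L$ is compact and convex.

Given $p\in\mathcal P$, apply Lemma 2 to $c=(p+8p_0)\mathbf 1_X$. Since $(p+8p_0)/9\in\mathcal P$, we have $c(X)\le9m$ and $Q_T(c)\le81am$. We obtain a set of $p$-weight at most $9\kappa\sqrt{am}$ whose deletion leaves components $K$ with

$$8p_0(K)\le6m+9\kappa\sqrt{am}\le6.4m.$$

Thus $u,v$ lie in a common component with probability at most $0.8$, and the indicator vector of this set belongs to $\mathcal L$. By the minimax theorem, a single $\ell\in\mathcal L$ satisfies

$$\sum_{v\in X}p(v)\ell(v)\le9\kappa\sqrt{am}\qquad\text{for all }p\in\mathcal P.$$

When $\mathcal P$ is one vector, we find $\ell$ by linear programming, using the usual distance variables.

Let $Z=\{v:\ell(v)\ge m^{-1/3}\}$. Then $\mu(Z)\le9\kappa\sqrt a\,m^{5/6}$.

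Put $\rho=\lceil m^{1/4}\rceil$. Every connected subgraph of $T[X\setminus Z]$ of radius at most $\rho$ has $p_0$-weight at most $0.9m$. Indeed, its vertices are at mutual $\ell$-distance at most $(2\rho+1)m^{-1/3}<0.01$. A larger weight would therefore give $\mathbb E\operatorname{dist}_\ell<0.19+0.01$.

*Step 2: region growing.* Put $\theta=m^{-1/5}$ and $g=2^{-\lceil m^{1/30}\rceil}$. Start with $T[X\setminus Z]$. While the current graph has a non-isolated vertex, choose one. Let $B_j$ be the ball of radius $j$ around it in the current graph, and let $L_j=B_j\setminus B_{j-1}$. We claim that some $1\le j\le\rho$ satisfies

$$\mu(L_{j+1})\le\theta\,(\mu(B_j)+g).$$

Suppose not. Since $B_{j-1}$ and $L_{j+1}$ are anticomplete, (S2) gives

$$\mu(B_{j+1})+g\ge(1+\theta)(\mu(B_{j-1})+g)$$

for all these $j$. Hence $m+1\ge g(1+\theta)^{\rho/2}\ge g\,2^{m^{1/20}/2}$, which is false for large $m$.

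Record the ball $B_j$, remove $B_{j+1}$, and continue. At the end, record each remaining isolated vertex as a ball.

Let $S$ consist of $Z$ and the removed layers $L_{j+1}$. The recorded balls are pairwise anticomplete. Their $\mu$-values therefore sum to at most $m$, and at most $\nu(X)\le1/g$ of them contain an edge. Consequently

$$\mu(S)\le\mu(Z)+\theta(m+1)\le m^{0.9}.$$

*Step 3: grouping.* The recorded balls have total $p_0$-weight at least $0.99m$, and each has $p_0$-weight at most $0.9m$. If one has weight at least $0.05m$, take it as $X_1$. Otherwise add balls to $X_1$ until its weight first reaches $0.05m$. Let $X_2$ be the union of the other balls.

Both sides have $p_0$-weight, and hence $\mu$-value, at least $0.05m$. The upper bounds follow from (S2). ∎

We will twice use the estimate $\sum_{j\ge0}0.96^{j/10}<250$.

**Lemma 4.** For $\eta\in(0,1)$ there is an integer $r=r(t,a,\eta)$ with the following property. Let $(T,\mathcal P)$ be $a$-sparse, with $\mu(V(T))\ge1$ and $\nu(X)\le\mu(X)$ for all $X$. Then there are $B\subseteq Y\subseteq V(T)$ such that

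$$1\le\mu(Y)\le r,\qquad\mu(B)\le\eta\,\mu(Y),\qquad N_T[Y\setminus B]\subseteq Y.$$

*Proof.* Take $r$ large, and start with $(Y,B)=(V(T),\emptyset)$. While $m=\mu(Y)>r$, apply Lemma 3 to $Y$ and set

$$Y_i=X_i\cup S,\qquad B_i=(B\cap X_i)\cup S.$$

Then $N_T[Y_i\setminus B_i]\subseteq Y_i$ and $1\le\mu(Y_i)\le0.96m$. Moreover,

$$\mu(Y_1)+\mu(Y_2)\ge m,\qquad\mu(B_1)+\mu(B_2)\le\mu(B)+2m^{0.9}.$$

So some $i$ satisfies $\mu(B_i)/\mu(Y_i)\le\mu(B)/m+2m^{-0.1}$. Continue with that pair. The final ratio is at most $500r^{-0.1}\le\eta$. ∎

**The basic example.** Let $\mathcal C$ be a packing avoiding $U$, and let $\Lambda\ge1$. Let $T$ be the touching graph of $\mathcal C$ together with the singletons of $U$. Let $\mathcal P$ consist of the vectors that lie in $\mathrm{STAB}(U)$ on $U$ and equal $1/\Lambda$ on $\mathcal C$. Then

$$\mu(X)=\alpha(X\cap U)+|X\cap\mathcal C|/\Lambda.\tag{1}$$

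Condition (S2) is clear. Every edge of $T$ has an end in $U$, so $\nu(X)\le\mu(X)$.

For (S1), write the restriction of $p$ to $X\cap U$ as the mean indicator vector of a random independent set $I$. Let $J$ be an independent copy of $I$, and put $N=|X\cap\mathcal C|$. The pairs inside $U$ contribute the expected number of equal or adjacent pairs in $I\times J$. By Lemma 1(a),

$$Q_T(p\mathbf 1_X)\le(1+4D)\,\mathbb E|I|+\frac{2D}{\Lambda}\bigl(\mathbb E|I|+N\bigr)+\frac N{\Lambda^2}\le(1+6D)\,p(X).$$

Thus Lemma 4 applies, and **its constant $r$ does not depend on $\Lambda$**.

**Corollary 5.** There is $d=d(t)$ such that $V(G)$ can be ordered, in polynomial time, so that $\alpha(N^+[v])\le d$ for every $v$. Here $N^+[v]$ consists of $v$ and its later neighbours.

*Proof.* Apply Lemma 4 to the basic example with $U=V(G)$, $\mathcal C=\emptyset$ and $\eta=1/2$. The set $Y\setminus B$ is nonempty, and each of its vertices satisfies $\alpha(N[v])\le r=:d$. Find a vertex with this property by exhaustive search, place it first, and recurse. ∎

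## 4. Few connected sets have many independent neighbours

Call $C$ *$k$-attached to $U$* if $C\cap U=\emptyset$ and $\alpha(N(C)\cap U)\ge k$.

**Lemma 6.** There are $k=k(t)$ and a nondecreasing function $f=f_t\ge1$ such that every packing of sets $k$-attached to $U$ has at most $f(\alpha(U))$ members.

*Proof.* Let $k$ be $2t$ plus the three-colour Ramsey number $R(2t,2t,t)$. For each member $C_i$, choose an independent set $\{u_{i,1},\dots,u_{i,k}\}\subseteq N(C_i)\cap U$.

Colour each pair $i<j$ by recording, for all $a,b$, which of these statements hold:

$$u_{i,a}u_{j,b}\in E(G),\qquad u_{i,a}\in N(C_j),\qquad u_{j,a}\in N(C_i).$$

If the packing is large enough in terms of $t$ and $\alpha(U)$, Ramsey's theorem gives a monochromatic subfamily $C_1,\dots,C_M$ with $M>\max(\alpha(U),t^2)$.

Fewer than $t$ indices $a$ satisfy $u_{1,a}\in N(C_2)$. Otherwise $t$ of these vertices form a constellation with $C_2,\dots,C_{t+1}$. Symmetrically, fewer than $t$ indices satisfy $u_{M,a}\in N(C_1)$. Call the remaining indices *private*.

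For private $a$, we have $u_{i,a}\in N(C_j)$ exactly when $i=j$. Hence all vertices $u_{i,a}$ with $a$ private are distinct. Each set $Z_a=\{u_{i,a}:i\le M\}$ is a clique or an independent set. Since $M>\alpha(U)$, it is a clique.

Colour a pair $a<b$ of private indices as follows: red if $u_{1,a}u_{2,b}$ is an edge; otherwise blue if $u_{1,b}u_{2,a}$ is an edge; otherwise green.

Suppose $2t$ indices are pairwise red. The vertices $u_{1,a}$ for the first $t$ of them and $u_{2,b}$ for the last $t$ then induce $K_{t,t}$, which is impossible. The blue case is symmetric. So there are $t$ pairwise green indices, and their cliques $Z_a$ are pairwise anticomplete.

Assign a different $i\le M$ to each pair $\{a,b\}$ of these $t$ indices, and keep $C_i$, $u_{i,a}$ and $u_{i,b}$. Contract each kept $C_i$ and the kept part of each $Z_a$. This gives a $K_t^{(1)}$ induced minor, a contradiction. ∎

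Fix this $k$ from now on. The separators improve the Ramsey bound to a linear one.

**Lemma 7.** There is $\Lambda=\Lambda(t)$ such that every packing $\mathcal C$ of sets $k$-attached to $U$ satisfies $|\mathcal C|\le\Lambda\,\alpha(U)$.

*Proof.* Let $r=r(t,1+6D,1/4)$ be given by Lemma 4, and put $\Lambda=8f(r)$. We use induction on $|U|$. We may assume $\mathcal C\ne\emptyset$, so $\alpha(U)\ge1$.

Apply Lemma 4 to the basic example, obtaining $B\subseteq Y$. Write $y=\mu(Y)\ge1$ and $b=\mu(B)\le y/4$. Let $A=(Y\setminus B)\cap U$.

The members of $\mathcal C$ in $Y\setminus B$ are $k$-attached to $Y\cap U$, and $\alpha(Y\cap U)\le r$. By Lemma 6, there are at most $f(r)=\Lambda/8$ of them. Hence (1) gives

$$\alpha(A)\ge y-b-\tfrac18>0.$$

The members of $\mathcal C\setminus Y$ have no neighbour in $A$, so they are $k$-attached to $U\setminus A$. Also, $A$ is anticomplete to $U\setminus Y$. By induction,

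$$\frac{|\mathcal C\setminus Y|}\Lambda\le\alpha(U\setminus A)\le\alpha(U\setminus Y)+\alpha(B\cap U)\le\alpha(U)-\alpha(A)+\alpha(B\cap U).$$

Adding $|\mathcal C\cap Y|/\Lambda\le\frac18+|B\cap\mathcal C|/\Lambda$, we get

$$\frac{|\mathcal C|}\Lambda\le\alpha(U)-\alpha(A)+b+\tfrac18\le\alpha(U)-y+2b+\tfrac14\le\alpha(U).\qquad∎$$

## 5. Proof of Theorem A

Delete all vertices of weight zero, and let $W=w(V(G))$. Put $q=\lceil4/\varepsilon\rceil$ and $R=q^{c}$, where $c$ is a sufficiently large even integer depending only on $t$. We make four kinds of deletions, each of total weight at most $W/q$.

### Blobs and levels

Fix the order from Corollary 5. Repeatedly choose a remaining vertex $v$ maximizing the weight of the remaining part of $N^+[v]$, and remove that part. Call the removed sets *blobs*. They partition the vertex set, each has independence number at most $d$, and their weights are nonincreasing.

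Give a blob $B$ the index $j\in\mathbb Z$ with $R^{j-1}<w(B)\le R^j$.

**Deletion 1.** Delete the blobs whose index lies in the residue class modulo $q$ of least total weight. This costs at most $W/q$.

The remaining blobs fall into *levels* $1,\dots,L$, some possibly empty. There are numbers $\sigma_i=R^q\sigma_{i-1}$ such that every blob $B$ of level $i$ satisfies

$$R\sigma_{i-1}<w(B)\le\sigma_i.\tag{2}$$

The number $L$ is polynomial in the input length. Let $V_i$ be the union of the blobs of level $i$, and let $V_{>i}=\bigcup_{j>i}V_j$. Let $b(Y)$ denote the number of blobs meeting a set $Y$.

We claim that

$$p_i:=\frac{w|_{V_i}}{4\sigma_i}\in\mathrm{STAB}(V_i).\tag{3}$$

By the greedy choice of blobs, $w(N^+[v]\cap V_i)\le\sigma_i$ for every $v\in V_i$. Select each $v\in V_i$ independently with probability $w(v)/(2\sigma_i)$, and keep it if no later neighbour is selected. The kept vertices form an independent set, and $v$ is kept with probability at least $w(v)/(4\sigma_i)$. This proves (3).

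### The invariant

We process the levels from light to heavy. While processing level $i$, we delete only vertices of $V_i$. Let $G_i$ be the graph induced by the surviving vertices of levels at most $i$, with $G_0$ empty. We maintain:

> **(I)** No component of $G_i$ is $k$-attached to $V_{>i}$.

### Cutting level $i$ into pieces

Let $T$ be the torso on $V_i$ with respect to the components of $G_{i-1}$. By (I), Lemma 1(b) applies to it.

For $Y\subseteq V_i$, use (3) to write $p_i\mathbf 1_Y$ as the mean indicator vector of a random independent set $I$ of $G$. Let $J$ be an independent copy. Then

$$Q_T(p_i\mathbf 1_Y)\le\mathbb E\bigl[\,|I|+2D'|I\cup J|\,\bigr]\le(1+4D')\,p_i(Y).$$

So $(T,\{p_i\})$ is $(1+4D')$-sparse, with $\mu(Y)=w(Y)/(4\sigma_i)$.

Starting with $Y=V_i$, recursively apply the first applicable rule.

1. **Deletion 2.** If $w(Y)<\sigma_{i-1}b(Y)/(qd)$, delete $Y$.
2. If $\mu(Y)\le\sqrt R$, declare $Y$ a *piece*.
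3. **Deletion 3.** Apply Lemma 3 to $Y$, delete the separator, and recurse on both sides.

Whenever rule 1 does not apply,

$$\nu(Y)\le\alpha(Y)\le d\,b(Y)\le4qd^2R^q\mu(Y).\tag{4}$$

In rule 3 we have $m=\mu(Y)>\sqrt R=q^{c/2}$. For large $c$, this gives $m\ge m_0$ and

$$\nu(Y)\le4qd^2m^{2q+1}\le2^{m^{1/30}}.$$

So the hypotheses of Lemma 3 hold. Both sides of each split are nonempty, so there are $O(n)$ recursive calls.

*Cost of Deletion 2.* The sets deleted at level $i$ are pairwise anticomplete in $T$, and hence in $G$. Each blob therefore meets at most $d$ of them. By (2), their total weight is at most $\sigma_{i-1}b(V_i)/q\le w(V_i)/q$.

*Cost of Deletion 3.* The separator of $Y$ has weight at most $m^{-0.1}w(Y)$. Charge $m^{-0.1}w(v)$ to each $v\in Y$. The successive values of $m$ at which $v$ is charged exceed $\sqrt R$, and each is at most $0.95$ times the previous one. The total charge to $v$ is thus at most $250R^{-1/20}w(v)\le w(v)/q$.

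### Restoring the invariant

Let $G_i'$ be induced by $V(G_{i-1})$ and the pieces of level $i$. Distinct pieces are anticomplete in the torso, so each component of $G_i'$ meets at most one piece.

**Deletion 4.** For each component $C$ of $G_i'$ that is $k$-attached to $V_{>i}$, delete $C\cap V_i$. The resulting graph is $G_i$.

What remains of such a component is a union of components of $G_{i-1}$. None of these is $k$-attached to $V_{>i}$, so (I) holds for $G_i$.

By Lemma 7, the number of affected components is at most

$$\Lambda\,\alpha(V_{>i})\le\Lambda d\,b(V_{>i}).$$

Each loses part of a single piece, and so loses weight at most $4\sqrt R\,\sigma_i$.

For a blob $B$ of level $j$, inequality (2) gives $\sum_{i<j}\sigma_i\le2\sigma_{j-1}<2w(B)/R$. The cost over all levels is therefore at most

$$4\Lambda d\sqrt R\sum_i\sigma_i\,b(V_{>i})\le4\Lambda d\sqrt R\sum_B\frac{2w(B)}R\le\frac{8\Lambda d}{\sqrt R}\,W\le\frac Wq.$$

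Thus the set $X$ of all deleted vertices has weight at most $4W/q\le\varepsilon W$.

### The tree decomposition

Create a node $(i,C)$ for every $1\le i\le L$ and every component $C$ of $G_i$. For $i<L$, its parent is $(i+1,C')$, where $C'$ is the component of $G_{i+1}$ containing $C$. Attach the nodes of level $L$ to a root with an empty bag. The bag of $(i,C)$ is

$$(C\cap V_i)\ \cup\ \bigl((N(C)\cap V_{>i})\setminus X\bigr).$$

Consider an edge $uv$ of $G-X$, with $u\in V_i$, $v\in V_j$ and $i\le j$. Both ends lie in the bag of the level-$i$ node whose component contains $u$.

A surviving vertex $v\in V_j$ occurs at exactly one node of level $j$, and at no higher node. Suppose it occurs at $(i,C)$ with $i<j$. Then $v$ has a neighbour in the parent component if $i+1<j$, and belongs to the parent component if $i+1=j$. In both cases it occurs at the parent. Its occurrences therefore form a subtree.

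This is a tree decomposition of $G-X$. Each set $C\cap V_i$ lies in at most one piece. By (4) and (I), every bag has independence number at most

$$4qd^2R^{q+1/2}+k=(2/\varepsilon)^{O_t(1/\varepsilon)}.$$

The algorithm uses only the ordering of Corollary 5, greedy steps, the single-vector case of Lemma 3, and searches for independent sets of size $k$. It runs in deterministic polynomial time. ∎

## 6. Proofs of Theorems B and C

Assume $n\ge2$. Apply Theorem A in $N=\lceil(2/\varepsilon)\log_2n\rceil$ rounds, obtaining sets $X_1,\dots,X_N$. In each round, give a vertex weight $2^e$ if it lies in exactly $e$ of the earlier sets.

The total weight grows by a factor of at most $1+\varepsilon$ per round. Hence the number of sets containing any given vertex is at most

$$\log_2n+N\log_2(1+\varepsilon)\le2\varepsilon N.\tag{5}$$

**Proof of Theorem B.** Let $O$ be an optimal solution for the input weights $w$. By (5), some $j$ satisfies $w(O\setminus X_j)\ge(1-2\varepsilon)w(O)$. The set $O\setminus X_j$ is feasible because $\Pi$ is hereditary. It therefore suffices to solve the problem exactly in every $G-X_j$ and return the best solution.

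Given a tree decomposition of bounded independence number, MWIS is solvable in polynomial time [9]. So is the problem of finding a maximum-weight induced subgraph that has treewidth at most a fixed constant and satisfies a fixed $\mathrm{CMSO}_2$ formula [20].

The treewidth restriction is automatic here. An induced subgraph belonging to $\Pi$ has bounded clique number, so by Ramsey's theorem it meets each bag in a bounded number of vertices. ∎

**Proof of Theorem C.** An induced-minor-closed class omitting $K_{s,s}$ lies in $\mathcal G_{2s}$. By (5), a uniformly random $X_j$ witnesses fractional tree-$\alpha$-fragility.

Conversely, suppose the class contains every $K_{s,s}$. Take a random set $X\subseteq V(K_{s,s})$ containing each vertex with probability at most $1/4$. Some outcome has $|X|\le s/2$, and then $K_{s,s}-X$ contains an induced $K_{h,h}$ with $h=\lceil s/2\rceil$. Since tree-$\alpha(K_{h,h})=h$ [9], the class is not fractionally tree-$\alpha$-fragile. ∎
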